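\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\QT}{\mathcal Q^1\mathcal T_g}
\newcommand{\QM}{\mathcal Q^1\mathcal M_g}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Ext}{\operatorname{Ext}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }

\title{Lattice Point Asymptotics for All Subgroups and a Growth Gap on Teichm\"uller Space.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be the mapping class group of a closed surface of genus $g\ge6$. We count the elements of an arbitrary coset of an arbitrary subgroup of $\Gamma$ in a Teichm\"uller ball. The error term has a power saving and does not depend on the subgroup. In particular, the growth exponents of subgroups of infinite index are bounded away from $6g-6$, as in Corlette's gap theorem. For every $g\ge3$ we also express the growth exponent of a subgroup, when it exceeds $6g-7$, in terms of the spectrum of the $SL_2(\R)$ action.
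\end{abstract}

\section{Introduction.}

Orbit counting in Teichm\"uller space is modelled on the theory that Margulis \cite{Mar} developed in negative curvature. For some lattices that theory extends to all subgroups at once. Consider a lattice in $Sp(m,1)$, $m\ge2$, acting on quaternionic hyperbolic space. Corlette \cite{Co} showed that its subgroups of infinite index grow more slowly than the lattice, by a definite exponential factor. Its subgroups of finite index obey a lattice point theorem whose error term is independent of the subgroup; see \cite{GN}. Both facts reflect Kazhdan's property (T), and both fail in the hyperbolic plane. In this paper we prove both for mapping class groups of genus at least six.

\subsection{Teichm\"uller space and quadratic differentials.}

Throughout, $g\ge3$, $n=3g-3$ and $h=2n=6g-6$. The mapping class group $\Gamma$ of a closed oriented surface of genus $g$ acts on Teichm\"uller space $\cT_g$ and preserves the Teichm\"uller metric $d$. Let $\pi:\QT\to\cT_g$ be the bundle of unit area holomorphic quadratic differentials, and put $\QM=\Gamma\backslash\QT$. The group $G=SL_2(\R)$ acts on $\QT$, commuting with $\Gamma$ and preserving the Masur--Veech measure $\mu$. The elements $a_t=\operatorname{diag}(e^t,e^{-t})$ give the unit speed geodesic flow. We write $K=SO(2)$.

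For $S\subset\Gamma$ and $X,Y\in\cT_g$, set
\[
N_R(S;X,Y)=\#\{\gamma\in S: d(X,\gamma Y)\le R\}.
\]
In the following theorem the asymptotics are due to Athreya, Bufetov, Eskin and Mirzakhani \cite[Theorem 1.2]{ABEM}, and the error term to Arana-Herrera \cite[Theorem 1.1]{AH}. Orbit points are counted with multiplicity.

\begin{theorem}\label{known}
There are $C_g,\kappa_0>0$ such that, uniformly for $X,Y$ in a compact set,
\[
N_R(\Gamma;X,Y)=C_ge^{hR}+O(e^{(h-\kappa_0)R}).
\]
\end{theorem}

The \emph{critical exponent} of a subgroup $H<\Gamma$ is
\[
\delta(H)=\limsup_{R\to\infty}\frac1R\log N_R(H;X,Y).
\]
It does not depend on $X$ or $Y$.

\subsection{Statement of results.}

\begin{theorem}[Uniform Lattice Point Asymptotics]\label{uniform}
Let $g\ge6$. There is $\kappa=\kappa(g)>0$ with the following property. For each compact $\cK\subset\cT_g$ there is $C>0$ such that for every subgroup $H<\Gamma$, every $\gamma_0\in\Gamma$, all $X,Y\in\cK$ and all $R\ge0$,
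\[
\left|N_R(\gamma_0H;X,Y)-\frac{C_g}{[\Gamma:H]}\,e^{hR}\right|\le Ce^{(h-\kappa)R}.
\]
The main term is read as zero when the index is infinite.
\end{theorem}

So the count is asymptotic once $R$ exceeds a fixed multiple of $\log[\Gamma:H]$. The case of infinite index gives the analogue of Corlette's theorem.

\begin{theorem}[Growth Gap]\label{gap}
Let $g\ge6$. Every subgroup $H<\Gamma$ of infinite index satisfies $\delta(H)\le6g-6-\kappa$.
\end{theorem}

Both results come from an estimate for unitary representations $(\rho,V)$ of $\Gamma$. Put
\[
A_R(X,Y)=\sum_{d(X,\gamma Y)\le R}\rho(\gamma),
\]
and let $P$ be the orthogonal projection onto the invariant vectors $V^\Gamma$.

\begin{theorem}[Ball Averages]\label{balls}
Let $g\ge6$. With $\kappa$ and $C$ as above, every unitary representation of $\Gamma$ satisfies
\[
\bigl\|A_R(X,Y)-C_ge^{hR}P\bigr\|\le Ce^{(h-\kappa)R}\qquad(X,Y\in\cK,\ R\ge0).
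\]
\end{theorem}

In particular, for every ergodic probability preserving action of $\Gamma$, averages over Teichm\"uller balls converge in $L^2$ at the rate $e^{-\kappa R}$.

Our last result is an analogue of the Elstrodt--Patterson--Sullivan formula \cite{Su}. Let $s(H)\in[0,1]$ be the largest complementary series parameter in the spectrum of $G$ on $L^2(H\backslash\QT)$; see \S\ref{notation}. Thus $s(H)=0$ exactly when this representation is tempered. Otherwise $(1-s(H)^2)/4$ is the bottom of the spectrum of the Laplacian along Teichm\"uller discs, taken with curvature $-1$.

\begin{theorem}[Growth and Spectrum]\label{eps}
Let $g\ge3$. For every subgroup $H<\Gamma$,
\[
\max\{\delta(H),\,6g-7\}=6g-7+s(H).
\]
Moreover $\delta(H)=6g-6$ if and only if $H$ is co-amenable, that is, $\ell^2(\Gamma/H)$ has almost invariant vectors.
\end{theorem}

\head{Earlier work.}
Arana-Herrera \cite{AH} notes that Theorem~\ref{known} extends to each fixed subgroup of finite index. Magee \cite{Mg} and Magee--R\"uhr \cite{MR} obtained spectral gaps that are uniform over congruence covers of strata of Abelian differentials. W.~Yang \cite{WY} proved $\delta(H)<h$ for weakly quasi-convex subgroups of infinite index, and Coulon \cite{Cn} studied the exponents of normal subgroups. Coulon, Dougall, Schapira and Tapie \cite{CDST} proved a co-amenability criterion and a growth gap for actions on Gromov hyperbolic spaces. Teichm\"uller space is not such a space.

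\head{The role of property (T).}
The genus restriction enters only through property (T) of $\Gamma$. This property is also necessary for Theorem~\ref{balls}, since $\|A_R\|=N_R(\Gamma;X,Y)$ whenever $\rho$ has almost invariant vectors. A recent preprint of Yang \cite{Y} announces property (T) for $g\ge5$, as reported in \cite{CFS}. An older preprint \cite{An} asserts that it fails. To make our results unconditional, we prove it for $g\ge6$ in the appendix. We have not seen the proof in \cite{Y} and claim no priority for that statement. Granting \cite{Y}, Theorems~\ref{uniform}--\ref{balls} also hold for $g=5$.

Our $\kappa$ is not explicit, and we do not prove that it can be chosen independently of $g$.

\subsection{Organization of the paper.}

In \S\ref{outline} we state four ingredients and deduce Theorems~\ref{uniform}--\ref{balls} from them. The first is an exact formula for volume in polar coordinates, proved in \S\ref{hodge}. The second is the square integrability of the weight in that formula, proved in \S\ref{zeros}. The third transfers spectral gaps from $\Gamma$ to $G$ and is proved in \S\ref{transfer}. The fourth is property (T), proved in the appendix. Theorem~\ref{eps} is proved in \S\ref{growth}.

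\section{Outline of Proof.}\label{outline}

\subsection{Notation and background.}\label{notation}

We write $A\ll B$ for $A=O(B)$. Implied constants may depend on $g$ and on a compact subset of $\cT_g$, but never on a representation of $\Gamma$. We normalize $\mu(\QM)=1$ and fix a smooth $\Gamma$-invariant volume form $v$ on $\cT_g$. Let $\cP\subset\QT$ be the principal stratum, which has full measure.

\head{Measured foliations.}
The map $q\mapsto(\Re q,\Im q)$ identifies the nonzero quadratic differentials with a conull set of pairs of measured foliations. Up to a constant, $\mu$ is the cone measure of $\nu\times\nu$, where $\nu$ is Thurston's measure. Both foliations of $q\in\QT$ have extremal length one on $\pi q$. See \cite[\S2]{ABEM} and \cite[\S2]{AH}.

\head{Induced representations.}
For a unitary representation $(\rho,V)$ of $\Gamma$, let $L^2(\rho)$ be the space of measurable $F:\QT\to V$ such that $F(\gamma q)=\rho(\gamma)F(q)$ and $\|F(\cdot)\|\in L^2(\QM)$. It is a unitary representation of $G$. For $\rho=\ell^2(\Gamma/H)$ it is $L^2(H\backslash\QT)$.

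\head{Spherical functions.}
Put
\[
\varphi_z(t)=\frac1{2\pi}\int_0^{2\pi}\|a_t(\cos\theta,\sin\theta)\|^{z-1}\,d\theta .
\]
Each $K$-invariant $F\in L^2(\rho)$ has a positive spectral measure $m_F$ on $[0,1]\cup i\R_+$, with $\langle a_tF,F\rangle=\int\varphi_z(t)\,dm_F(z)$. For $z\in(0,1]$ we have $\varphi_z(t)\asymp_z e^{(z-1)t}$, and $\varphi_z(t)$ is positive and increasing in $z$. For imaginary $z$ we have $|\varphi_z(t)|\le\varphi_0(t)\ll(1+t)e^{-t}$.

Let $s(\rho)$ be the supremum of the real parts of the points in the supports of the measures $m_F$. We write $s(H)$ for $s(\ell^2(\Gamma/H))$. For $K$-invariant $F,F'$,
\begin{equation}\label{decay}
|\langle a_tF',F\rangle|\ll(1+t)e^{(s(\rho)-1)t}\|F\|\|F'\|.
\end{equation}
Also $s(\rho)=1$ if and only if $L^2(\rho)$ has almost $G$-invariant vectors.

We use the following theorem of Avila--Resende \cite{AR} and Avila--Gou\"ezel \cite{AG}: \emph{the functions of mean zero in $L^2(\QM)$ have no almost $G$-invariant vectors.} We call this the scalar spectral gap.

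\subsection{Measure in polar coordinates.}

The next proposition is an exact form of \cite[Proposition 2.5]{ABEM}. The function $\lambda$ is the Hubbard--Masur function of \cite{ABEM}, taken relative to $v$.

\begin{proposition}\label{polar}
There are a constant $c>0$, a function $\lambda>0$ on $\cP$ invariant under $\Gamma\times K$, and a $\Gamma$-invariant function $w:\cP\times(0,\infty)\to[0,1]$, such that for Borel $\Theta\ge0$ on $\cT_g\times\cT_g$,
\[
\iint\Theta\,dv\,dv=c\int_0^\infty e^{ht}\int_{\QT}\Theta(\pi q,\pi a_tq)\,\lambda(q)\lambda(a_tq)\,w(q,t)\,d\mu(q)\,dt .
\]
For almost every $q$, $w(q,t)\to1$ as $t\to\infty$.
\end{proposition}

The function $\lambda$ is unbounded near the multiple zero locus. The following bound lets us use \eqref{decay} without truncating it.

\begin{proposition}\label{L2}
For every compact $\cK\subset\cT_g$, we have $\lambda\in L^2(\pi^{-1}\cK,\mu)$.
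\end{proposition}

\subsection{Mixing.}

\begin{theorem}\label{spec}
Let $g\ge3$. Then $s(\rho)=1$ if and only if $\rho$ has almost invariant vectors.
\end{theorem}

\begin{theorem}[cf.\ \cite{Y}]\label{T}
For $g\ge6$, the group $\Gamma$ has property (T).
\end{theorem}

\begin{corollary}\label{sg}
For $g\ge6$ there is $s_g<1$ such that $s(\rho)\le s_g$ whenever $V^\Gamma=0$.
\end{corollary}

\begin{proof}
Suppose $s(\rho_k)\to1$, where no $\rho_k$ has nonzero invariant vectors. Then $\rho=\bigoplus\rho_k$ has $s(\rho)=1$. By Theorem~\ref{spec} it has almost invariant vectors, which contradicts Theorem~\ref{T}.
\end{proof}

\subsection{Counting.}\label{counting}

Fix a compact $\cK\subset\cT_g$, and let $\cK_1$ be its closed $1$-neighborhood. For $u\in V$ and a bounded Borel function $\chi\ge0$ supported in $\cK_1$, put
\[
F_{\chi,u}(q)=\lambda(q)\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}\pi q)\,\rho(\gamma)u .
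\]
Let $\Phi$ be this function when $\rho$ is trivial, $u=1$ and $\chi=1_{\cK_1}$. Proper discontinuity and Proposition~\ref{L2} give $\Phi\in L^2(\QM)$. In general
\begin{equation}\label{dom}
\|F_{\chi,u}(q)\|\le\|\chi\|_\infty\|u\|\,\Phi(q),
\end{equation}
so $F_{\chi,u}$ is a $K$-invariant element of $L^2(\rho)$. Proposition~\ref{polar} and unfolding give
\begin{multline}\label{unfold}
\iint\chi(X)\chi'(Y)\,\langle A_R(X,Y)u',u\rangle\,dv(X)\,dv(Y)\\
=c\int_0^Re^{ht}\int_{\QM}\langle F_{\chi',u'}(a_tq),F_{\chi,u}(q)\rangle\,w(q,t)\,d\mu\,dt .
\end{multline}

We first show that $w$ may be replaced by $1$. Positivity reduces this to the trivial representation.

\begin{lemma}\label{werror}
There is $\kappa_1=\kappa_1(g)>0$ such that
\[
E(R):=\int_0^Re^{ht}\int_{\QM}\Phi(q)\Phi(a_tq)\,(1-w(q,t))\,d\mu\,dt\ll e^{(h-\kappa_1)R}.
\]
\end{lemma}

\begin{proof}
Write $E(R)=I_1(R)-I_w(R)$, according to the two terms of $1-w$. By the scalar spectral gap, $I_1(R)$ is a constant times $e^{hR}$, up to an error with a power saving. The same holds for $I_w(R)$, by \eqref{unfold} and Theorem~\ref{known}. Both savings depend only on $g$.

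The inner integral in $E(R)$ is at most $\|\Phi\,(1-w(\cdot,t))\|_2\|\Phi\|_2$, which tends to $0$ by dominated convergence. Hence $E(R)=o(e^{hR})$, and the two main terms cancel.
\end{proof}

\head{Proof of Theorem~\ref{balls}.}
On $V^\Gamma$ the operator $A_R(X,Y)$ is the scalar $N_R(\Gamma;X,Y)$, and Theorem~\ref{known} applies. So assume $V^\Gamma=0$. We may also assume $R\ge2$.

For $0<\epsilon\le1$, let $\chi$ and $\chi'$ be the indicator functions of the $\epsilon$-balls about $X$ and $Y$, normalized to have integral one. They are $\ll\epsilon^{-h}$. Put
\[
\widetilde A_R=\iint\chi(X')\chi'(Y')\,A_R(X',Y')\,dv\,dv .
\]
In \eqref{unfold} write $w=1-(1-w)$. Bound the first part by \eqref{decay} and Corollary~\ref{sg}, and the second by \eqref{dom} and Lemma~\ref{werror}. This gives
\[
\|\widetilde A_R\|\ll\epsilon^{-2h}e^{(h-\kappa_2)R},\qquad\kappa_2=\min\{\kappa_1,(1-s_g)/2\}.
\]
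The coefficients of $\rho(\gamma)$ in $A_R(X,Y)$ and in $\widetilde A_R$ lie in $[0,1]$. They agree unless $|d(X,\gamma Y)-R|\le2\epsilon$. By Theorem~\ref{known},
\[
\|A_R(X,Y)-\widetilde A_R\|\ll\epsilon e^{hR}+e^{(h-\kappa_0)R}.
\]
Take $\epsilon=e^{-\kappa_2R/(2h+1)}$. The theorem follows with $\kappa=\min\{\kappa_0,\kappa_2/(2h+1)\}$. \qed

\head{Proof of Theorems~\ref{uniform} and~\ref{gap}.}
Take $\rho=\ell^2(\Gamma/H)$, with its standard basis $e_{\gamma H}$. Then
\[
\langle A_R(X,Y)e_H,e_{\gamma_0H}\rangle=N_R(\gamma_0H;X,Y),\qquad
\langle Pe_H,e_{\gamma_0H}\rangle=\frac1{[\Gamma:H]}.
\]
Now apply Theorem~\ref{balls}. \qed

\section{The Hodge Norm.}\label{hodge}

Here we prove Proposition~\ref{polar}.

\subsection{Period coordinates.}\label{periods}

Let $q\in\cP$ and $X=\pi q$. Let $W$ be the odd part of the real first cohomology of the orienting double cover of $q$. It is a symplectic vector space of dimension $h$. The periods $[\sqrt q\,]=x+iy\in W\otimes\mathbb C$ are local coordinates on the cone over $\cP$. In them $G$ acts linearly, and $\mu$ is the cone measure of a multiple of $dx\,dy$.

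Let $J=J_q$ be the Hodge star on $W$. The classes of holomorphic forms make up $W^{1,0}=\{u+iJu\}$, and $y=Jx$. The Hodge norm is obtained by pairing $u$ with $Ju$. Let $W^0$ be the symplectic complement of $\operatorname{span}(x,y)$. It is preserved by $J$ and is parallel along $G$-orbits. We have a $G$-invariant splitting
\begin{equation}\label{split}
T\cP=\mathfrak{sl}_2(\R)\oplus(W^0\otimes\R^2).
\end{equation}

We use two standard facts.
\begin{itemize}
\item[(H1)] The kernel of $d\pi$ on the cone is $W^{1,0}$. Up to a constant, the isomorphism $(W\otimes\mathbb C)/W^{1,0}\to T_X\cT_g$ is dual to the map $\phi\mapsto[\phi/\sqrt q\,]$ from quadratic differentials on $X$ to $W^{1,0}$. See \cite{DH,KW}.
\item[(H2)] Along the flow, the logarithm of the Hodge norm of a parallel class is $1$-Lipschitz in $t$. The Lyapunov exponents of $W^0$ with respect to $\mu$ lie in $(-1,1)$. See \cite[\S2]{Fo}.
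\end{itemize}

By (H1), the map $(\dot x,\dot y)\mapsto\dot y-J\dot x$ identifies $T_X\cT_g$ with $W$. Define $\lambda(q)$ as the ratio of $v$ to the symplectic volume of $W$ under this identification. The symplectic volume is the volume of the Hodge metric, so duality gives
\begin{equation}\label{gram}
\lambda(q)=\mathrm{const}\cdot\det\left(\int_X\frac{\phi_i\overline{\phi_j}}{|q|}\right)_{1\le i,j\le n}.
\end{equation}
Here $(\phi_i)$ is a basis of quadratic differentials whose dual basis is unimodular for $v$. In particular $\lambda$ is $K$-invariant, as was observed in \cite{AH} using \cite{Du}.

\subsection{Proof of Proposition~\ref{polar}.}

By Teichm\"uller's theorem, $(q,t)\mapsto(\pi q,\pi a_tq)$ is a bijection from $\QT\times(0,\infty)$ onto the complement of the diagonal. It is smooth on each stratum, so the lower strata have null image.

We compute its Jacobian on $\cP\times(0,\infty)$, using the symplectic volume of $W\oplus W$ on the target. Passing to $v\times v$ then multiplies the answer by $\lambda(q)\lambda(a_tq)$.

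The differential is block diagonal with respect to \eqref{split}. On $\mathfrak{sl}_2(\R)\oplus\R\partial_t$ it is the differential of polar coordinates on a Teichm\"uller disc. This block contributes a constant times $\sinh2t$.

Write $J_t=J_{a_tq}$. On $W^0\otimes\R^2$ the differential is
\[
(\dot x,\dot y)\longmapsto(\dot y-J_0\dot x,\ e^{-t}\dot y-e^tJ_t\dot x).
\]
Up to sign, its determinant is that of $e^tJ_0^{-1}J_t-e^{-t}$ on $W^0$. The operator $J_0^{-1}J_t$ expresses the Hodge inner product at time $t$ in terms of the one at time $0$. It is positive and symplectic, so its eigenvalues are $e^{\pm2\sigma_i}$ with $\sigma_i\ge0$, $1\le i\le n-1$. The total Jacobian is therefore a constant times $e^{ht}w(q,t)$, where
\[
w(q,t)=(1-e^{-4t})\prod_{i=1}^{n-1}\bigl(1-e^{-2(t-\sigma_i)}\bigr)\bigl(1-e^{-2(t+\sigma_i)}\bigr).
\]
By (H2), we always have $\sigma_i\le t$, and $t-\sigma_i\to\infty$ for almost every $q$. Hence $0\le w\le1$ and $w\to1$ almost everywhere. \qed

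\section{The multiple zero locus.}\label{zeros}

Here we prove Proposition~\ref{L2}. Formula \eqref{gram} defines a homogeneous function on the cone. It suffices to prove that this function is square integrable near each nonzero differential $q_0$.

\head{Coordinates.}
Let $q_0$ have distinct zeros of orders $k_1,\dots,k_m$. We use the Hubbard--Masur coordinates \cite{HM}, as described in \cite[Appendix A]{ABEM}. On a disc $D_l$ about the $l$-th zero, a nearby $q$ has the form $P_l(z)\,dz^2$. The polynomial $P_l$ is monic of degree $k_l$, and its roots sum to zero.

If $q_0$ is not the square of an Abelian differential, the free coefficients of the $P_l$ form part of a local coordinate system. If $q_0$ is a square, they satisfy the single relation
\begin{equation}\label{relation}
\sum_lb_l=0,\qquad b_l=\oint\sqrt{P_l}\,dz .
\end{equation}
Here $b_l$ is a nonzero multiple of the coefficient of $z^{k_l/2-1}$, plus a polynomial in the higher coefficients. After dropping one such coefficient, the remaining ones form part of a coordinate system. In both cases the Masur--Veech measure has bounded density in these coordinates.

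Let $\Delta$ denote the Vandermonde product. Let $\mathcal D(q)$ be the product over $l$ of $|\Delta|$ evaluated at the roots of $P_l$. The proposition follows from the next two lemmas.

\begin{lemma}
Near $q_0$ we have $\lambda\ll\mathcal D^{-3/4}$.
\end{lemma}

\begin{proof}
For a monic $P$ of degree $k$ with distinct roots $z_1,\dots,z_k$ in a disc $D$, put
\[
I(P)=\det\left(\int_D\frac{z^a\bar z^b}{|P|}\right)_{0\le a,b<k}
=\frac1{k!}\int_{D^k}\frac{|\Delta(u)|^2}{\prod_a|P(u_a)|}\,du .
\]
Let $\phi$ be a quadratic differential. On $D_l$, divide $\phi$ by $P_l$ with remainder $r_l$. The quotient and remainder are bounded in terms of a fixed norm $\|\phi\|$, so
\[
\int_X\frac{|\phi|^2}{|q|}\ll\|\phi\|^2+\sum_l\int_{D_l}\frac{|r_l|^2}{|P_l|}.
\]
The Hermitian forms in the sum are bounded below on polynomials of degree less than $k_l$. Taking determinants and using \eqref{gram}, we get $\lambda\ll\prod_lI(P_l)$.

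For $S\subset\{1,\dots,k\}$, the Cauchy--Vandermonde identity reads
\[
\frac{\Delta(u)\,\Delta(z_S)}{\prod_a\prod_{i\in S}(u_a-z_i)}
=\pm\det\Bigl[(u_a-z_i)^{-1}\ (i\in S),\ 1,\ u_a,\dots,u_a^{k-|S|-1}\Bigr]_{1\le a\le k}.
\]
Multiply the identities for $S$ and $S^c$, and expand the two determinants. In each term, each $u_a$ occurs in at most two singular factors, and their poles are distinct. Its integral is therefore $\ll L$, where $L=1+\max_{i\ne j}\bigl|\log|z_i-z_j|\bigr|$. Hence
\[
I(P)\ll\frac{L^k}{|\Delta(z_S)|\,|\Delta(z_{S^c})|}.
\]
Take the geometric mean over all $S$. Two given roots lie on the same side for half of the subsets. Thus $I(P)\ll L^k|\Delta(z)|^{-1/2}\ll|\Delta(z)|^{-3/4}$.
\end{proof}

\begin{lemma}
The function $\mathcal D^{-3/2}$ is integrable near $q_0$.
\end{lemma}

\begin{proof}
Lebesgue measure on the coefficients of $P_l$ is a multiple of $|\Delta|^2$ times Lebesgue measure on its roots. This settles the case where $q_0$ is not a square.

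For squares we use downward induction on $m$. Let $Z$ be the hypersurface \eqref{relation} in the space of coefficients. A point of $Z\setminus\{0\}$ near $0$ corresponds to differentials with more than $m$ distinct zeros. Near such a differential, $\mathcal D$ is comparable to the function attached to that differential. So $\mathcal D^{-3/2}$ is locally integrable on a punctured neighborhood of $0$ in $Z$, by induction and the first case.

Multiply the roots of each $P_l$ by $r^{2/(k_l+2)}$. This multiplies every $b_l$ by $r$, so it preserves $Z$. It scales Lebesgue measure on $Z$ by $r^A$ and $\mathcal D^{-3/2}$ by $r^{-B}$, where
\[
A=2\sum_l(k_l-1)-2,\qquad
B=\frac32\sum_l\frac{k_l(k_l-1)}{k_l+2}<\frac32\sum_l(k_l-1).
\]
All $k_l$ are even and their sum is $4g-4$, so $\sum(k_l-1)\ge2g-2$. Therefore $A-B>g-3\ge0$. The integrals over dyadic shells for this dilation form a convergent geometric series.
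\end{proof}

\section{Almost invariant vectors.}\label{transfer}

Here we prove Theorem~\ref{spec}. An almost invariant sequence either retains a part that does not oscillate, or oscillates at ever higher frequencies. The first case produces an invariant vector. We exclude the second by a microlocal version of the classical proof of relative property (T) for $SL_2(\R)\ltimes\R^2$.

\begin{lemma}\label{hopf}
For any unitary representation $(\rho,V)$, the $a_t$-invariant elements of $L^2(\rho)$ are the constant functions with values in $V^\Gamma$.
\end{lemma}

\begin{proof}
This is Hopf's argument. Let $F\in L^2(\rho)$ be continuous, with compact support modulo $\Gamma$. Let $\bar F$ be its projection to the $a_t$-invariant vectors. Along some sequence of times, the forward and backward averages of $F$ converge to $\bar F$ almost everywhere.

Suppose that $\Re q=\Re q'$, and that this foliation is uniquely ergodic and has no saddle connections. By Masur's theorem \cite{Ma}, $d(\pi a_tq,\pi a_tq')\to0$ as $t\to\infty$. There is no time shift, because the common foliation has the same extremal length at both points. A unit differential depends continuously on the endpoints of the unit segment it generates. Hence $\|F(a_tq)-F(a_tq')\|\to0$.

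Extend $\bar F$ to the cone by scale invariance. It then agrees almost everywhere with a function of $\Re q$, and likewise with a function of $\Im q$. By Fubini's theorem for $\nu\times\nu$, it is constant. Since such $F$ are dense, the lemma follows.
\end{proof}

\begin{lemma}\label{nomeasure}
There is no $\Gamma\times G$-invariant Radon measure on the cosphere bundle $S^*\cP$ that projects to $\mu$.
\end{lemma}

\begin{proof}
Suppose $m$ is such a measure. It is finite modulo $\Gamma$. Split $T^*\cP=E^+\oplus E^0\oplus E^-$, dually to the decomposition into strong stable, flow and strong unstable directions. By (H2), at almost every point the Lyapunov exponents are positive on $E^+$, zero on $E^0$ and negative on $E^-$.

If a covector over such a point has two nonzero components, the ratio of their Hodge norms tends to $0$ or $\infty$ along the flow. Its ray is then not recurrent. By Poincar\'e recurrence, $m$ is carried by $\mathcal E=E^+\cup E^0\cup E^-$.

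We claim that every $K$-orbit meets $\mathcal E$ in a finite set. Decompose a nonzero covector $\xi$ by \eqref{split}. Suppose its second component is nonzero, and view it as a linear map $W^0\to\R^2$. A rotation can put $\xi$ in $\mathcal E$ only by moving the image of this map into a coordinate axis. Only finitely many rotations do so. If instead $\xi\in\mathfrak{sl}_2(\R)^*$, it must be rotated into one of the three weight lines of $a_t$. None of these lines is fixed by $K$, so again there are finitely many such rotations.

Since $m$ is $K$-invariant, Fubini's theorem gives $m(\mathcal E)=0$. This is a contradiction.
\end{proof}

\head{Proof of Theorem~\ref{spec}.}
Suppose first that $u_k\in V$ are almost invariant unit vectors. Define $F_k\in L^2(\rho)$ to equal $u_k$ on a fundamental domain. By dominated convergence, the $F_k$ are almost $G$-invariant. So $s(\rho)=1$.

Conversely, let $F_k\in L^2(\rho)$ be almost $G$-invariant unit vectors. The scalar functions $\|F_k(\cdot)\|$ are also almost invariant. By the scalar spectral gap,
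\begin{equation}\label{modulus}
\|F_k(\cdot)\|\to1\quad\text{in }L^2(\QM).
\end{equation}

Fix a nonprincipal ultrafilter $\omega$, and let $(\rho^\omega,V^\omega)$ be the ultrapower representation. There is $F\in L^2(\rho^\omega)$ such that
\[
\int\psi F\,d\mu=\Bigl(\int\psi F_k\,d\mu\Bigr)_k\in V^\omega
\]
for all compactly supported $\psi\in L^2(\QT)$. To construct $F$ on a compact set, prescribe its coefficients in an orthonormal basis by this formula. They are square summable by Bessel's inequality.

The function $F$ is $G$-invariant. By Lemma~\ref{hopf}, it is a constant $\Gamma$-invariant vector of $V^\omega$. If this vector is nonzero, then $\rho$ has almost invariant vectors, and we are done.

Suppose that $F=0$. Then $\lim_\omega\|(B\otimes1)F_k\|=0$ for every finite rank operator $B$ on $L^2$ of a compact set, and hence for every compact operator. We may now form the microlocal defect measure of G\'erard and Tartar \cite{Ge,Ta}. For a classical pseudodifferential operator $B$ of order zero on $\cP$ with compactly supported kernel, put
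\[
\ell(B)=\lim_\omega\int_\cP\langle(B\otimes1)F_k,F_k\rangle\,d\mu .
\]
Operators of negative order are compact, so $\ell(B)$ depends only on the principal symbol $\sigma(B)$. Also $\ell(B^*B)\ge0$. Hence $\ell(B)=\int\sigma(B)\,dm$ for a positive Radon measure $m$ on $S^*\cP$.

Taking $B$ to be a multiplication operator and using \eqref{modulus}, we see that $m$ projects to $\mu$. The functional $\ell$ is invariant under conjugation by $\Gamma$, because the $F_k$ are equivariant. It is invariant under conjugation by $G$, because they are almost invariant. So $m$ is $\Gamma\times G$-invariant, which contradicts Lemma~\ref{nomeasure}. \qed

\section{Growth of subgroups.}\label{growth}

We now prove Theorem~\ref{eps}. Fix $H<\Gamma$ and $X\in\cT_g$. Write $s=s(H)$ and $N(R)=N_R(H;X,X)$.

\head{The upper bound.}
Apply \eqref{unfold} to $\rho=\ell^2(\Gamma/H)$, with $u=u'=e_H$ and with $\chi=\chi'$ the indicator function of the unit ball about $X$. The integrand on the right is nonnegative, so replacing $w$ by $1$ can only increase it. By \eqref{decay},
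\[
N(R-2)\ll\int_0^R(1+t)e^{(h-1+s)t}\,dt .
\]
Hence $\delta(H)\le h-1+s$.

\head{The lower bound.}
Let $\cK$ be the closed ball of radius $D$ about $X$. We claim that for all $\gamma\in\Gamma$,
\begin{equation}\label{bowen}
\mu\{q:\pi q\in\cK,\ \pi a_tq\in\gamma\cK\}\ll e^{-ht}.
\end{equation}
For such $q$ we have $\Ext_{\Im q}(X)\le e^{2D}$. Since $\Re a_tq=e^t\Re q$, we also have $\Ext_{\Re q}(\gamma X)\le e^{2D-2t}$. The measure $\nu$ is $\Gamma$-invariant and homogeneous of degree $h$. So these two conditions define a set of $\nu\times\nu$ measure $\ll e^{-ht}$, which contains the cone over our set. This proves \eqref{bowen}.

Let $F$ be a bounded $K$-invariant function on $H\backslash\QT$, supported over the image of $\cK$. Summing \eqref{bowen} over $\gamma\in H$ gives
\begin{equation}\label{upperF}
|\langle a_tF,F\rangle|\le C_F\,e^{-ht}N(t+2D).
\end{equation}
As $D$ varies, such $F$ are dense among the $K$-invariant vectors. If $0<z<s$, one of them therefore has $m_F((z,1])>0$. For this $F$,
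\[
\langle a_tF,F\rangle\ge m_F((z,1])\,\varphi_z(t)-O\bigl((1+t)e^{-t}\bigr).
\]
Comparing with \eqref{upperF} gives $\delta(H)\ge h-1+z$. This proves the formula. The last assertion of Theorem~\ref{eps} now follows from Theorem~\ref{spec}. \qed

\appendix

\section{Appendix: Proof of Theorem~\ref{T}.}

Let $g\ge6$. A \emph{cocycle} for $(\rho,V)$ is a map $b:\Gamma\to V$ such that $\gamma\cdot u=\rho(\gamma)u+b(\gamma)$ is an action. We use Shalom's theorem \cite{Sh}: a finitely generated group without property (T) has a cocycle that is not a pointwise limit of coboundaries.

We turn such a cocycle into an equivariant holomorphic map, following the harmonic map approach of Korevaar--Schoen and Mok \cite{KS,Mo}. We then expand this map near a separating node. The identity \eqref{ward} used there is the usual sewing relation for vector fields on curves; compare \cite{BS}.

\subsection{Dehn twists.}

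The first assertion below is the argument of Bridson and Putman \cite{Br,Pu}.

\begin{lemma}\label{twist}
Let $b$ be a cocycle and $S$ a power of a Dehn twist. Write $\rho(S)=\int e^{2\pi i\theta}dE(\theta)$, with $\theta\in(-\frac12,\frac12]$. Then
\[
E(\{0\})b(S)=0,\qquad\int|\theta|^{-1}\,d\|E(\theta)b(S)\|^2<\infty .
\]
\end{lemma}

\begin{proof}
The complement of the twisting curve has a component of genus at least three. The mapping class group of that bordered surface is perfect \cite[Chapter 5]{FM}. So $S$ is central in a perfect subgroup $Z<\Gamma$. For $z\in Z$,
\begin{equation}\label{central}
(\rho(z)-1)b(S)=(\rho(S)-1)b(z).
\end{equation}
Thus $u_0=E(\{0\})b(S)$ is $Z$-invariant, and $z\mapsto\langle b(z),u_0\rangle$ is a homomorphism. It vanishes, and evaluating it at $S$ gives $u_0=0$.

For $\eta>0$, let $I$ be $(\eta,\frac14)$ or $(-\frac14,-\eta)$. Put $u=(\rho(S)-1)^{-1}E(I)b(S)$. By \eqref{central}, $(\rho(z)-1)u=E(I)b(z)$ for $z\in Z$. The function $\psi(z)=\Im\langle\rho(z)u,u\rangle$ satisfies $\psi(z^{-1})=-\psi(z)$ and
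\[
|\psi(zz')-\psi(z)-\psi(z')|\le\|b(z)\|\,\|b(z')\|.
\]
Writing $S$ as a fixed product of commutators, we see that $\psi(S)$ is bounded independently of $\eta$. On the other hand,
\[
\psi(S)=\int_I\frac{\sin2\pi\theta}{|e^{2\pi i\theta}-1|^2}\,d\|E(\theta)b(S)\|^2 .
\]
Let $\eta\to0$.
\end{proof}

\subsection{An equivariant holomorphic map.}

By \cite{Lo}, there is a torsion-free normal subgroup $\Gamma'<\Gamma$ of finite index such that $M=\Gamma'\backslash\cT_g$ has a smooth Deligne--Mumford compactification $\overline M$. Its boundary is a normal crossings divisor. The local monodromy is generated by powers $S_1,\dots,S_k$ of disjoint Dehn twists.

Give $M$ a complete K\"ahler metric of Poincar\'e type. In a boundary chart, $S_j$ acts by $x_j\mapsto x_j+1$ on a coordinate $x_j+iy_j$ with $y_j>1$. The metric is comparable to $\sum(dx_j^2+dy_j^2)/y_j^2$ plus a Euclidean term.

\begin{lemma}\label{holo}
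If $\Gamma$ does not have property (T), there are a cocycle and a nonconstant holomorphic map $f:\cT_g\to V$ such that $f(\gamma X)=\gamma\cdot f(X)$ and $\int_M|df|^2<\infty$.
\end{lemma}

\begin{proof}
Let $b$ be a cocycle that is not a limit of coboundaries. Averaging over $\Gamma/\Gamma'$ shows that its restriction to $\Gamma'$ has the same property.

We first build a smooth equivariant map of finite energy. In a boundary chart, let $\theta=(\theta_j)$ be the joint spectral parameter of the $\rho(S_j)$. On $\{\theta_j\ne0\}$ put $u=(e^{2\pi i\theta_j}-1)^{-1}b(S_j)$. These definitions agree on overlaps because the $S_j$ commute. The formal vector $u$ may have infinite norm. By Lemma~\ref{twist}, however, its spectral measure $m$ satisfies $\int|\theta|\,dm<\infty$, and $b(S_j)=(\rho(S_j)-1)u$ for all $j$. Therefore
\[
U=\Bigl(\exp\Bigl(2\pi\sum_j(i\theta_jx_j-|\theta_j|y_j)\Bigr)-1\Bigr)u
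\]
is a smooth $V$-valued map, equivariant under the $S_j$. On the strip $0\le x_j\le1$,
\[
\|U\|^2\ll\sum_j\int\min(1,|\theta|^2y_j^2)\,dm,\qquad
|dU|^2\ll\sum_j\int\theta_j^2y_j^2e^{-4\pi|\theta_j|y_j}\,dm .
\]
Integrating against $\prod dx_j\,dy_j/y_j^2$ bounds both by a multiple of $\int|\theta|\,dm$.

In interior charts use constant maps. Glue all the local maps with a smooth partition of unity on $\overline M$. Its gradients are bounded in the Poincar\'e metric. Near any point of $\overline M$, two local maps differ by an $L^2$ section, by the first estimate above. We obtain a $\Gamma'$-equivariant map $U$ with $dU\in L^2$.

Regard $dU$ as a one-form on $M$ with values in the flat unitary bundle defined by $\rho$. Let $\eta$ be its projection orthogonal to the differentials of compactly supported sections. Then $\eta$ is closed, coclosed and square integrable.

If $\eta$ were zero, there would be sections $s_k$ with $d(U-s_k)\to0$ in $L^2$. The Poincar\'e inequality would give constants $c_k\in V$ with $U-s_k-c_k\to0$ in $L^2_{\rm loc}(\cT_g)$. Then $b(\gamma)=\lim(c_k-\rho(\gamma)c_k)$ for $\gamma\in\Gamma'$, which we have excluded. So $\eta\ne0$.

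Since $M$ is K\"ahler, the $(1,0)$ and $(0,1)$ parts of $\eta$ are harmonic. Since $M$ is complete and they lie in $L^2$, they are closed. These standard arguments apply unchanged to flat Hilbert bundles. After replacing $V$ by its conjugate if necessary, we have a nonzero closed holomorphic $L^2$ form.

Its primitive on $\cT_g$ is equivariant for an affine action of $\Gamma'$. The direct sum of its translates by coset representatives is equivariant for the induced affine action of $\Gamma$.
\end{proof}

\subsection{Expansion at a separating node.}

Let $f$ and $b$ be as in Lemma~\ref{holo}. Choose a curve that separates the surface into pieces of genus $3$ and $k=g-3\ge3$, and let $T$ be its Dehn twist. Let $\Lambda<\Gamma$ be the mapping class group of the bordered piece of genus $k$. The twist $T$ is central in $\Lambda$.

Write $V=V_0\oplus V_1$, where $V_0$ is the space of $\rho(T)$-invariant vectors. The group that preserves both pieces acts affinely on each summand. By Lemma~\ref{twist}, $T$ acts trivially on $V_0$. So the action on $V_0$ factors through the product $\Mod_{3,1}\times\Mod_{k,1}$ of the pointed mapping class groups.

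\begin{lemma}\label{fixed}
The affine action of $\Lambda$ on $V_0$ has a fixed point.
\end{lemma}

\begin{proof}
Let $(X,x)\in\cT_{3,1}$ and $(C,p)\in\cT_{k,1}$, with local coordinates $z$ and $w$ centered at $x$ and $p$. For small $\zeta\ne0$, the gluing $zw=\zeta$ produces a smooth surface whose marking is defined up to powers of $T$. Let $F$ be the $V_0$-component of $f$ at this surface.

The function $F$ is single valued and holomorphic in $\zeta$ and in holomorphic parameters for the data. In a plumbing chart, finite energy gives $\int\|\partial_\zeta F\|^2\,|d\zeta|^2<\infty$ on almost every slice. So the negative Laurent coefficients vanish, and
\[
F=\sum_{m\ge0}\zeta^mF_m(X,x,z;\,C,p,w).
\]
Here $F_0$ is an equivariant holomorphic map on $\cT_{3,1}\times\cT_{k,1}$, independent of $z$ and $w$. The $F_m$ with $m\ge1$ are equivariant for the \emph{linear} action of $\Mod_{3,1}$. So are the derivatives of $F_0$ in the second factor.

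For $j\ge0$, let $L_j$ be the derivative at $\epsilon=0$ under the change of coordinate $z\mapsto z+\epsilon z^{j+1}$. Let $L'_{-j}$ be the derivative under regluing the coordinate disc of $C$ by $w\mapsto w+\epsilon w^{1-j}$. Thus $L'_{-1}$ moves the point $p$, and $L'_{-2}$ induces the Schiffer variation at $p$. The two families of operators act on different variables, so they commute.

The gluings $(z+\epsilon z^{j+1})w=\zeta$ and $z(w+\epsilon\zeta^jw^{1-j})=\zeta$ agree to first order in $\epsilon$. Hence
\begin{equation}\label{ward}
L_0F_m=-mF_m,\qquad L_jF_m=L'_{-j}F_{m-j}\quad(j\ge1),
\end{equation}
where $F_m=0$ for $m<0$. Any two coordinates at $x$ are joined by a path of coordinates. So these identities determine how $F_m$ transforms.

We shall use that a holomorphic section of a flat unitary bundle over a compact connected complex manifold is parallel. Indeed, its squared norm is plurisubharmonic, hence constant, and this forces its derivative to vanish.

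\emph{First order.} Fix $X$ and $(C,p,w)$, and let $x$ vary. The vector $\phi=L'_{-1}F_0$ is a holomorphic section of a flat unitary bundle on $X$, so it is parallel. Suppose $\phi\ne0$. By \eqref{ward}, the scalar $a=\langle F_1,\phi\rangle/\|\phi\|^2$ satisfies
\[
L_0a=-a,\qquad L_1a=1,\qquad L_ja=0\quad(j\ge2).
\]
This says that a multiple of $a$ is a holomorphic affine connection on $X$. No such connection exists, because the canonical bundle has nonzero degree. Hence $L'_{-1}F_0$ vanishes identically.

\emph{Second order.} The boundary of the moduli space of genus three curves in its Satake compactification has codimension two. So there is a non-isotrivial family $Z\to B$ of smooth genus three curves over a compact curve $B$. Let $(X,x)$ range over $Z$, and again fix $(C,p,w)$. The section $\psi=L'_{-2}F_0$ is parallel on $Z$.

Put $\alpha=L'_{-1}F_1$. By \eqref{ward} and the first step, $L_0\alpha=-\alpha$ and $L_j\alpha=0$ for $j\ge1$. So $\alpha$ is the coefficient of a holomorphic one-form along the fibers of $Z$. Let $\alpha'$ be the $z$-derivative of this coefficient at $x$. Then $L_0\alpha'=-2\alpha'$, $L_1\alpha'=-2\alpha$, and $L_j\alpha'=0$ for $j\ge2$. Consequently $\beta=F_2+\alpha'/2$ satisfies
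\[
L_0\beta=-2\beta,\qquad L_1\beta=0,\qquad L_2\beta=\psi,\qquad L_j\beta=0\quad(j\ge3).
\]
These are the transformation rules of the Schwarzian derivative. If $\psi\ne0$, a multiple of $\langle\beta,\psi\rangle/\|\psi\|^2$ is therefore a holomorphic family of projective connections on the fibers of $Z\to B$.

No such family exists; see also \cite{DG}. Indeed, its difference from the Fuchsian projective connection is a smooth family of quadratic differentials. This defines a $(1,0)$-form on $B$. By \cite{ZT,Mc}, the exterior derivative of that form is a nonzero multiple of the pulled back Weil--Petersson form. That contradicts Stokes' theorem. Hence $\psi=0$.

Now fix $(X,x)$ in the family $Z$. By the first step, $F_0(X,x;\cdot)$ descends from $\cT_{k,1}$ to $\cT_k$. By the second, its differential kills all Schiffer variations, and these span the tangent space. So this $\Lambda$-equivariant map is constant, and its value is a fixed point.
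\end{proof}

\subsection{Proof of Theorem~\ref{T}.}

Suppose that $\Gamma$ does not have property (T), and take $f$ and $b$ from Lemma~\ref{holo}. The form $\Omega=i\partial\bar\partial\|f\|^2$ is closed, semipositive and $\Gamma$-invariant. It is the pullback of the K\"ahler form of $V$. Its class in $H^2(\Gamma;\R)$ is thus a nonzero constant times the class of the area cocycle
\[
\mathfrak a(\gamma,\gamma')=\Im\langle b(\gamma),\rho(\gamma)b(\gamma')\rangle .
\]

The Satake boundary has codimension two, so $M$ contains compact curves through a general point in a general direction. Since $f$ is nonconstant, $\Omega$ has positive integral on one of them. Hence $[\mathfrak a]\ne0$.

By Harer's theorem \cite{Ha}, $H^2(\Gamma;\R)$ is spanned by the Hodge class. This class restricts nontrivially to $\Lambda$, because $k\ge3$. Therefore $[\mathfrak a|_\Lambda]\ne0$.

On the other hand, $\mathfrak a|_\Lambda$ is the sum of the area cocycles of the actions on $V_0$ and $V_1$. The first is a coboundary by Lemma~\ref{fixed}. For the second, let $E$ be the spectral measure of $\rho(T)$. By \eqref{central}, the cocycle $E(\{|\theta|>\eta\})\,b|_\Lambda$ is a coboundary for every $\eta>0$. As $\eta\to0$, these converge pointwise to the $V_1$-component of $b|_\Lambda$. So the second area cocycle is a pointwise limit of coboundaries, and it vanishes on every $2$-cycle. Thus $[\mathfrak a|_\Lambda]=0$, a contradiction. \qed

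\end{document}
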